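\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title{Optimal repulsion between singular values of random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an $n\times n$ matrix with i.i.d.\ centered subgaussian entries of variance one. We prove that every gap between its singular values satisfies
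$$\P\big(\sigma_k(A)-\sigma_{k+1}(A)\le \epsilon n^{-1/2}\big)\le C\epsilon^2+2e^{-cn}.$$
This replaces the linear bound of Han by the optimal quadratic one, and raises the lower bound on the smallest gap from order $n^{-3/2}$ to order $n^{-1}$.

More generally, we bound the probability that $\sigma_k-\sigma_{k+\ell}\le\epsilon\ell n^{-1/2}$ by $(C\epsilon)^{\ell(\ell+3)/2}+2e^{-cn}$, uniformly in $k$ and $\ell$, and we show that this exponent is sharp. For singular values of size $O(\sqrt n)$ we only need a non-constant entry law with finite variance. The same estimates are proven for rectangular matrices of bounded aspect ratio and for eigenvalues of random symmetric matrices.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an $n\times n$ matrix with i.i.d.\ real entries and singular values $\sigma_1\ge\dots\ge\sigma_n$. Vu \cite[Conjecture 8.5]{Vu} conjectured that for random signs these are distinct with high probability. This was proved independently by Christoffersen, Luh, O'Rourke and Shearer \cite{CLOS} and by Han \cite{Han}. For centered subgaussian entries of variance one, the main theorem of \cite{Han} is the estimate
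\begin{equation}\label{eq:han}
\max_k\P(\sigma_k-\sigma_{k+1}\le\epsilon n^{-1/2})\le C\epsilon+e^{-cn}.
\end{equation}

The parallel problem for the eigenvalues of a symmetric matrix is older. Tao and Vu \cite{TV} proved that the spectrum is simple. Nguyen, Tao and Vu \cite{NTV} asked for the size of $\P(\lambda_k-\lambda_{k+\ell}\le\epsilon n^{-1/2})$ and gave the first repulsion bounds for discrete entries; see also Nguyen \cite{Ng}. Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS2} proved the bound $(C\epsilon)^\ell+e^{-cn}$, and Song and Wang \cite{SW} raised the exponent to $\ell(\ell+1)/2$.

For a single gap all these estimates are linear in $\epsilon$, as they would be for independent points. The Gaussian ensembles have exponent $2$, and exponent $\ell(\ell+3)/2$ in general. Repulsion of the Gaussian strength is known for Wigner matrices with smooth entries \cite{ESY,BEYY,Bou}, and the comparison method of Zhang \cite{Zh} treats atomic laws with sufficiently many atoms, with polynomial error terms. Two questions remain.
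\begin{enumerate}
\item Do the Gaussian exponents hold for arbitrary discrete entries, down to exponentially small $\epsilon$?
\item Is the subgaussian hypothesis needed?
\end{enumerate}
We answer the first question affirmatively. For the second, we show that two moments suffice in the part of the spectrum of size $O(\sqrt n)$, whereas no finite number of moments suffices for the whole spectrum and all $\ell$.

\subsection{Repulsion in the singular value spectrum}
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\xi$ be a non-constant real random variable with $\E\xi^2<\infty$, and fix $K,\mathbf a\ge1$. Let $A$ be an $N\times n$ matrix whose entries are independent copies of $\xi$, where $n\le N\le\mathbf an$. Then for all $k,\ell\ge1$ with $k+\ell\le n$ and all $\epsilon\ge0$,
$$\P\big(\sigma_k-\sigma_{k+\ell}\le\epsilon\ell n^{-1/2},\ \sigma_k\le K\sqrt n\big)\le (C\epsilon)^{\ell(\ell+3)/2}+2e^{-cn},$$
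where $C,c>0$ depend only on $\xi$, $K$ and $\mathbf a$.
\end{theorem}

For centered subgaussian entries, $\P(\sigma_1>K\sqrt n)\le2e^{-n}$ when $K$ is large. Together with a union bound over $k$, this gives the following improvement of \eqref{eq:han}.

\begin{corollary}\label{cor}
If $\xi$ is also centered and subgaussian, the condition $\sigma_k\le K\sqrt n$ can be deleted from Theorem \ref{thm:main}. In particular,
\begin{align}
\max_k\P(\sigma_k-\sigma_{k+1}\le\epsilon n^{-1/2})&\le C\epsilon^2+2e^{-cn},\notag\\
\P\big(\min_k(\sigma_k-\sigma_{k+1})\le\epsilon n^{-1}\big)&\le C\epsilon^2+2e^{-cn}.\label{eq:min}
\end{align}
\end{corollary}

With only two moments, the condition can still be deleted for $k\ge\vartheta n$, for any fixed $\vartheta>0$; see Fact \ref{fact:det}. The next result shows that the exponent cannot be raised and that the condition cannot be deleted in general.

\begin{proposition}\label{prop:sharp}
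\begin{enumerate}
\item Let $\xi$ be standard Gaussian and $\ell\le n/2$. For at least half of the indices $k\le n-\ell$ and all $\epsilon\in(0,1]$,
$$\P(\sigma_k-\sigma_{k+\ell}\le\epsilon\ell n^{-1/2})\ge(c\epsilon)^{\ell(\ell+3)/2},$$
where $c>0$ depends only on $\mathbf a$.
\item For each $s\ge2$ there is a centered non-constant $\xi$ with $\E|\xi|^s<\infty$ for which Theorem \ref{thm:main}, without the condition $\sigma_k\le K\sqrt n$, is false for $k=1$ and every fixed $\ell\ge2s$.
\end{enumerate}
\end{proposition}

\begin{remark}
As in \cite{Han}, the aspect ratio is bounded and all gaps are measured in the bulk unit $n^{-1/2}$. We do not obtain the better estimates expected at a soft edge, where the typical spacing is larger, and we do not determine the best rate $c$.
\end{remark}

\subsection{Repulsion of eigenvalues: the symmetric case}
The same proof applies to symmetric matrices. We list eigenvalues in decreasing order.

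\begin{theorem}\label{thm:sym}
Let $\xi$ and $K$ be as in Theorem \ref{thm:main}, and let $\E\xi_0^2<\infty$. Let $H$ be an $n\times n$ real symmetric matrix with independent entries, distributed as $\xi$ above the diagonal and as $\xi_0$ on it. Put $\mathcal K=[-K\sqrt n,K\sqrt n]$. For all $k,\ell\ge1$ with $k+\ell\le n$ and all $\epsilon\ge0$,
\begin{equation}\label{eq:symgap}
\P\big(\lambda_k-\lambda_{k+\ell}\le\epsilon\ell n^{-1/2},\ \lambda_k,\lambda_{k+\ell}\in\mathcal K\big)\le(C\epsilon)^{\ell(\ell+3)/2}+2e^{-cn}.
\end{equation}
Moreover, for every $q\ge1$ and every fixed interval $\mathcal I\subset\mathcal K$ of length $\epsilon qn^{-1/2}$,
\begin{equation}\label{eq:weg}
\P(\mathcal I\text{ contains at least $q$ eigenvalues})\le(C\epsilon)^{q(q+1)/2}+2e^{-cn}.
\end{equation}
The constants $C,c>0$ depend only on $\xi$, $\xi_0$ and $K$.
\end{theorem}

Thus \eqref{eq:min} holds for the eigenvalues of a symmetric sign matrix. It also holds for the adjacency matrix of $G(n,p)$ with $p\in(0,1)$ fixed: outside an event of exponentially small probability, the top eigenvalue has order $n$ and all others lie in $\mathcal K$. The order $n^{-1}$ is that of the smallest GOE gap \cite{FTW}, while the linear bounds above give only $n^{-3/2}$. The case $q=1$ of \eqref{eq:weg} extends the least singular value theorem of \cite{CJMS2} to entries with finite variance. Coincidences $\lambda_i=-\lambda_j$ are a different problem, for which we refer to \cite{LOS}.

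\subsection{Main difficulties, key steps and related work}
Suppose that a symmetric matrix has a cluster of $q$ eigenvalues, and delete one row and column $X$. The minor has a cluster of $q-1$ eigenvalues, and $X$ is almost orthogonal to the corresponding eigenvectors. This observation is due to Nguyen, Tao and Vu \cite{NTV}, and Song and Wang \cite{SW} iterate it, gaining $\epsilon^{q-1}$ at each step. We use the same recursion but gain $\epsilon^q$. The additional factor comes from the Schur complement, which imposes one \emph{quadratic} constraint on $X$.

The first difficulty is that the quadratic form can be close to a form of rank one, so that its density need not be bounded even for Gaussian $X$. We show that on the event of interest its gradient has norm of order one. For Gaussian $X$ one could now appeal to the bounded surface area of quadrics \cite{Kane}. For discrete $X$ we replace the condition on the norm of the gradient by a condition on one random linear functional of it. The new condition is convex, so it survives the usual squaring of the characteristic function, which evaluates the gradient at the midpoint of two copies of $X$. No local law is needed.

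The second difficulty is arithmetic: linear combinations of the gradient and the eigenvectors must stay away from lattices up to an exponentially large scale. Here we follow the plan of \cite{CJMS1,CJMS2}, which uses a threshold function, a zeroed-out matrix and a second moment computation. That plan builds on \cite{RV,Tik}, and Han \cite{Han} adapted it to two blocks. We change it in two ways. We measure volumes instead of counting nets, so that a determinant bound can replace the operator norm; for other ways to handle heavy tails see \cite{RT,Liv}. We also split the coordinates into three blocks, which removes the need for the conditioned inverse Littlewood--Offord theorem. For exact singularity of symmetric matrices, an exponential bound without moment assumptions was recently given in \cite{LYY}.

\subsection{Organization of the paper}
Section \ref{sec:gaps} deduces Theorems \ref{thm:main} and \ref{thm:sym} from two structural results, which are proved in Section \ref{sec:arith}. Section \ref{sec:aux} contains the proof of Proposition \ref{prop:sharp}.

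\section{Small gaps}\label{sec:gaps}

The constants $C,c>0$ depend only on $\xi,\xi_0,K,\mathbf a$ and may change from line to line. We assume that $n$ is large; for bounded $n$ the theorems are trivial once $c$ is small. We write $\|\cdot\|$ for the Euclidean and operator norms, and $x_R$ for the restriction of $x$ to a set $R$ of coordinates. Vectors in $\R^R$ are identified with their extensions by zero.

We use Esseen's inequality in the following form, obtained by integrating against a product of Fej\'er kernels. For a finite measure $\nu$ on $\R^d$ and any cube $\mathcal Q$ of side $1/t_0$ parallel to the axes,
\begin{equation}\label{eq:ess}
\nu(\mathcal Q)\le C^d(2t_0)^{-d}\int_{[-t_0,t_0]^d}|\hat\nu(t)|\,dt.
\end{equation}

\subsection{Reduction to one row and proof outline}

\begin{notation}
We let $H$ be an $m\times m$ random symmetric matrix of one of two types.
\begin{itemize}
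\item[(S)] The entries are as in Theorem \ref{thm:sym}. We put $V_1=V_2=[m]$.
\item[(R)] $H=\left(\begin{smallmatrix}0&A\\A^T&0\end{smallmatrix}\right)$, where $A$ has i.i.d.\ entries distributed as $\xi$. Its rows are indexed by $V_1$, its columns by $V_2$, and $[m]=V_1\sqcup V_2$.
\end{itemize}
We call $V_1,V_2$ the \emph{sides} and put $V_1^*=V_2$, $V_2^*=V_1$. All sides that occur have between $n/2$ and $\mathbf an$ elements. In type (R), $\lambda_j(H)=\sigma_j(A)$ for $j\le\min(|V_1|,|V_2|)$.
\end{notation}

Let $\xi'$ be an independent copy of $\xi$. Fix $K_0\ge1$ and $p_0>0$ such that $|\xi-\xi'|/2$ lies in $[K_0^{-1},K_0]$ with probability at least $p_0$.

\begin{definition}
A vector $x\in\R^m$ is \emph{balanced} if $\|x_{V_1}\|=\|x_{V_2}\|$. A \emph{shift} is a diagonal matrix $\Delta$ which takes a constant value $\nu_V$ on each side $V$, with $|\nu_{V_1}\nu_{V_2}|\le K^2n$. A \emph{weight} is a vector with at least $p_0n/4$ coordinates of modulus in $[K_0^{-1},K_0]$.
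\end{definition}

The two structural results are as follows.

\begin{proposition}\label{prop:inc}
There are constants $\kappa,L_0,c>0$ such that, for each fixed subspace $Y\subset\R^m$ with $\dim Y\le2$, the following holds with probability at least $1-e^{-cn}$. If $\Delta$ is a shift, $x\ne0$ is balanced and $\dist((H-\Delta)x,Y)\le\kappa\sqrt n\|x\|$, then $\|\Delta\|\le L_0\sqrt n$ and
\begin{equation}\label{eq:inc}
\|x_{V\setminus S}\|\ge\kappa\|x\|\quad\text{for each side $V$ and each $S\subset V$ with }|S|\le\kappa n.
\end{equation}
\end{proposition}

\begin{theorem}\label{thm:arith}
There is a constant $c_*>0$ such that, for each fixed subspace $Y$ with $\dim Y\le2$ and each fixed weight $w$, the following holds with probability at least $1-e^{-c_*n}$. If $\Delta$ is a shift, $x$ is balanced, $\|x\|\le e^{c_*n}$ and
$$\dist((H-\Delta)x,Y)\le n^{1/4}\min(\sqrt n,\|x\|),$$
then $\sum_a\sin^2(w_ax_a)\ge c_*\min(n,\|x\|^2)$.
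\end{theorem}

Fix $k$ and $\delta>0$. For $k+q-1\le\min(|V_1|,|V_2|)$, let $\mathcal E_q(H)$ be the event that $\lambda_k,\dots,\lambda_{k+q-1}\in\mathcal K$ and $\lambda_k-\lambda_{k+q-1}\le\delta$. For a fixed interval $\mathcal I\subset\mathcal K$ of length at most $\delta$, let $\mathcal F_q(H)$ be the event that $\mathcal I$ contains at least $q$ eigenvalues.

\begin{proposition}\label{prop:step}
Let $q\le\sqrt n$, $\epsilon\ge e^{-c_*n/10}$ and $\delta=\epsilon q/\sqrt n$. Let $B$ be the minor of $H$ obtained by deleting one index of $V_1$. If $q\ge2$, then
$$\P(\mathcal E_q(H))\le\min\{1,(C\epsilon)^q\}\,\P(\mathcal E_{q-1}(B))+e^{-cn}.$$
In type (S) the same holds for $q\ge1$ with $\mathcal F$ in place of $\mathcal E$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:sym}]
Put $\delta=\epsilon\ell/\sqrt n$, and suppose first that $\ell+1\le\sqrt n$. By monotonicity we may assume $\epsilon\ge2e^{-c_*n/10}$. Apply Proposition \ref{prop:step} successively for $q=\ell+1,\dots,2$, with $\epsilon\ell/q$ in place of $\epsilon$. Since $(\ell/q)^q\le e^\ell$,
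$$\P(\mathcal E_{\ell+1}(H))\le\prod_{q=2}^{\ell+1}(C\epsilon\ell/q)^q+\ell e^{-cn}\le(e^2C\epsilon)^{\ell(\ell+3)/2}+\ell e^{-cn}.$$

For larger $\ell$, put $\ell_0=\lfloor\sqrt n\rfloor-1$. By pigeonhole, some $\ell_0$ consecutive gaps in the cluster have total length at most $2\epsilon\ell_0/\sqrt n$. If $\epsilon$ is below a small constant, the first case bounds the probability of this by $n(2^{-\ell_0^2/2}+2e^{-cn})$, which is exponentially small. Otherwise the claim is trivial for large $C$. This proves Theorem \ref{thm:main} and \eqref{eq:symgap}.

For \eqref{eq:weg} with $q\le\sqrt n$, the same iteration runs down to $\mathcal F_0$ and yields the exponent $1+\dots+q$. For $q>\sqrt n$ the pigeonhole argument applies again.
\end{proof}

The rest of this section proves Proposition \ref{prop:step}. By Cauchy interlacing, $\mathcal E_q(H)\subset\mathcal E_{q-1}(B)$ and $\mathcal F_q(H)\subset\mathcal F_{q-1}(B)$. We may therefore assume $\epsilon\le1$, so that $\delta\le1$.

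\subsection{Linear and quadratic constraints}
Let $i\in V_1$ be the deleted index, $J=V_2\setminus\{i\}$ and $X=(H_{ai})_{a\in J}$. The vector $X$ has i.i.d.\ coordinates and is independent of $(B,H_{ii})$.

We define an orthonormal basis $(v_j)$ of $\R^J$ and numbers $s_1\ge s_2\ge\cdots$. In type (S) they are the eigenvectors and eigenvalues of $B$. In type (R), let $A'$ be $A$ without row $i$. Then they are the right singular vectors and singular values of $A'$, the latter padded with zeros, and we put $u_j=A'v_j/s_j$ when $s_j>0$.

Assume that $\mathcal E_{q-1}(B)$ holds and put $\mu=s_k$. For the second assertion of Proposition \ref{prop:step}, assume instead $\mathcal F_{q-1}(B)$ and let $\mu$ be the midpoint of $\mathcal I$. In both cases $\mu\in\mathcal K$, and at least $q-1$ of the $s_j$ are within $\delta$ of $\mu$. Call $j$ \emph{near} if $|s_j-\mu|\le20\delta$.
\begin{itemize}
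\item $B$ is \emph{crowded} if there are at least $q$ near indices. Let $E$ be the span of $q$ of the corresponding $v_j$.
\item Otherwise $B$ is \emph{isolated}. Let $E$ be the span of the $q-1$ near $v_j$, and put
$$\Gamma=\sum_{j\text{ not near}}\gamma_jv_jv_j^T,\qquad\Lambda=\sqrt{q/n}\,\Gamma,$$
where $\gamma_j=1/(s_j-\mu)$ in type (S) and $\gamma_j=\mu/(s_j^2-\mu^2)$ in type (R).
\end{itemize}
Let $P$ be the orthogonal projection onto $E$. All these objects depend only on $B$. Note that $P\Lambda=0$ and $\|\Lambda\|\le1/\epsilon$. If $B$ is isolated and of type (R), then $\mu>20\delta$, since otherwise $k,\dots,k+q-1$ would all be near.

\begin{lemma}\label{lem:det}
Let $\mathcal U$ be spanned by $q$ orthonormal eigenvectors of $H$ with eigenvalues within $\delta$ of $\mu$, and let $P_{\mathcal U}$ be the projection onto it. Suppose that all vectors of $\mathcal U$ are balanced and that $r=\|P_{\mathcal U}e_i\|^{-1}\in[2,\infty)$. Then $\|PX\|\le30\delta r$. If $B$ is isolated, then also
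$$r/4\le\|\Gamma X\|\le2r,\qquad|X^T\Gamma X-(H_{ii}-\mu)|\le6\delta r^2.$$
\end{lemma}

\begin{proof}
The vector $p=r^2P_{\mathcal U}e_i$ has $p_i=1$ and $\|p\|=r$. Let $p'$ consist of its other coordinates. Since $\|(H-\mu)p\|\le\delta r$, both
$$f=X+(B-\mu)p'\qquad\text{and}\qquad f_0=H_{ii}-\mu+\langle X,p'\rangle$$
have norm at most $\delta r$. Projecting the first identity onto the eigenvectors of $B$ with eigenvalues within $20\delta$ of $\mu$ gives $\|PX\|\le21\sqrt2\,\delta r$. The factor $\sqrt2$ is needed in type (R), where the eigenvector attached to $v_j$ is $(u_j,v_j)/\sqrt2$, or $(0,v_j)$ if $s_j=0$.

Now let $B$ be isolated. Its spectral projection $\Pi$ on $[\mu-\delta,\mu+\delta]$ has rank $q-1$, and its other eigenvalues are more than $20\delta$ away from $\mu$. Let $G$ be the inverse of $B-\mu$ on the kernel of $\Pi$, extended by zero. Then $\|G\|\le1/(20\delta)$. As above, $\|\Pi X\|\le2\delta r$ and $\|PX\|\le3\delta r$.

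The space $\mathcal U_0=\{u\in\mathcal U:u_i=0\}$ has dimension $q-1$ and is orthogonal to $p'$. Each $u\in\mathcal U_0$ satisfies $\|(B-\mu)u\|\le\delta\|u\|$, hence $\|u-\Pi u\|\le\|u\|/20$. So every unit vector in the range of $\Pi$ equals $\Pi u$ for some $u\in\mathcal U_0$ with $\|u\|\le2$. Since $|\langle p',\Pi u\rangle|=|\langle p',u-\Pi u\rangle|$, we get $\|\Pi p'\|\le r/10$. Therefore
$$GX+p'=\Pi p'+Gf$$
has norm at most $3r/20$. Taking the inner product of this identity with $X$ gives
$$|X^TGX-(H_{ii}-\mu)|\le|f_0|+\|\Pi X\|\,r+\|GX\|\,\|f\|\le5\delta r^2.$$

In type (S), $G=\Gamma$. In type (R), the $J\times J$ block of $G$ is $\Gamma-\sum_{j\text{ near}}v_jv_j^T/(2s_j+2\mu)$. The last sum has norm at most $1/(40\delta)$ and acts only on $PX$. It therefore changes $(GX)_J$ by at most $3r/40$, and the quadratic form by at most $\delta r^2$. In both types $\|\Gamma X+p'_J\|\le r/4$. Finally $r/2\le\|p'_J\|\le r$, because $p$ is balanced and $r\ge2$.
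\end{proof}

We will have $r$ of order $\sqrt{n/q}$. The lemma then implies, for a constant $C_0$ and a number $\tau$ determined by $(B,H_{ii})$, that
\begin{align}
\|PX\|&\le C_0\epsilon\sqrt q,\label{eq:lin}\\
|X^T\Lambda X-\tau|&\le C_0\epsilon\sqrt q,\qquad C_0^{-1}\le\|\Lambda X\|\le C_0.\label{eq:quad}
\end{align}
Let $\mathcal G_i$ be the event \eqref{eq:lin} if $B$ is crowded, and the intersection of \eqref{eq:lin} and \eqref{eq:quad} if $B$ is isolated.

\subsection{Fourier decay from the minor}
Call a triple $(y_1,y_2,w)$ of vectors in $\R^J$ \emph{good} if the conclusion of Theorem \ref{thm:arith} holds for $B$, $Y=\operatorname{span}(y_1,y_2)$ and $w$. This does not depend on the signs of the coordinates of $w$.

\begin{lemma}\label{lem:decay}
Let $(y_1,y_2,w)$ be good and let $\theta\in E$ satisfy $\|\theta\|\le10\sqrt n/\epsilon$. If $B$ is crowded, put $x=\theta$. If $B$ is isolated, put $x=\theta+\Lambda y$, where $y\in Y$, $\|Py\|\le5\sqrt{n/q}$ and $\|y\|\le e^{c_*n/2}$. Then
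$$\prod_{a\in J}|\cos(w_ax_a)|\le Ce^{-c\|x\|^2}+e^{-cn}.$$
\end{lemma}

\begin{proof}
We may assume $\|x\|\ge1$. The hypotheses give $\|x\|\le e^{c_*n}/2$ and $\delta\|\theta\|\le\min(10q,\|x\|)$. Since $|\cos t|\le e^{-\sin^2(t)/2}$, it suffices to find a shift $\Delta$ and a balanced $\hat x$ with $\hat x_J=x$ and
$$\dist((B-\Delta)\hat x,Y)\le C(\delta\|\theta\|+1).$$
Put $\tilde y=\sqrt{q/n}\,y$, with $\tilde y=0$ in the crowded case. Then $\|P\tilde y\|\le5$.

\emph{Type (S).} Take $\hat x=x$ and $\Delta=\mu I$, and use $(B-\mu)x-\tilde y=(B-\mu)\theta-P\tilde y$.

\emph{Type (R), crowded.} If $\mu>20\delta$, take $\hat x=(\sum_{j\text{ near}}\langle\theta,v_j\rangle u_j,\theta)$ and $\Delta=\mu I$. If $\mu\le20\delta$, take $\hat x=(\|\theta\|u,\theta)$ and $\Delta=0$, where $u$ is a unit left singular vector of $A'$ for $s_k=\mu$.

\emph{Type (R), isolated.} Write $x_j,\theta_j,\tilde y_j$ for coordinates in the basis $(v_j)$. Define $z=\sum_{s_j>0}z_ju_j$ by $z_j=(\mu\theta_j+\tilde y_j)/s_j$ for near $j$, and $z_j=s_jx_j/\mu$ otherwise. Then
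$$A'^Tz-\mu x=\tilde y,\qquad A'x-\mu z=\sum_{j\text{ near}}\frac{(s_j^2-\mu^2)\theta_j-\mu\tilde y_j}{s_j}\,u_j.$$
Near indices have $|s_j-\mu|\le\delta$ and $s_j\ge\mu/2$, so the last vector has norm at most $3\delta\|\theta\|+10$. As $q\ge2$, we have $z\neq0$ for a dense set of $\theta$, and by continuity we may assume $z\ne0$. Put $R=\|x\|/\|z\|$ and $\hat x=(Rz,x)$. Let $\Delta$ equal $\mu/R$ on the first side and $\mu R$ on the second. This is a shift, and $(B-\Delta)\hat x=(A'x-\mu z,R\tilde y)$.
\end{proof}

Let $X'$ be an independent copy of $X$, and put
$$U=(X+X')/2,\qquad W=(X-X')/2.$$
Exchanging $X_a$ with $X'_a$ shows that, given $U$ and $(|W_a|)_a$, the signs of the $W_a$ are independent and uniform. Also, $W$ is a weight with probability at least $1-e^{-cn}$. Let $g_0$ be an independent standard Gaussian vector in $\R^J$. By Theorem \ref{thm:arith}, Fubini's theorem and Markov's inequality, all $B$ outside a set of probability $e^{-cn}$ satisfy
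$$\P\big((U,g_0,W)\text{ is not good}\mid B\big)\le e^{-cn}.$$
We call such $B$ \emph{typical}.

\subsection{A joint linear and quadratic Littlewood--Offord estimate}

\begin{proposition}\label{prop:LO}
For typical $B$ as above, $\P(\mathcal G_i\mid B,H_{ii})\le(C\epsilon)^q+e^{-cn}$.
\end{proposition}

\begin{proof}
Fix $B$ and $H_{ii}$. Put $g=(I-P)g_0+n^{-3}Pg_0$. Its density is at most $n^{3q}=e^{o(n)}$ times that of $g_0$. Hence, using also Chebyshev's inequality for $\|U\|$, the event
$$\mathcal A=\big\{(U,g,W)\text{ is good},\ \|Pg\|\le n^{-2},\ \|U\|+\|g\|\le e^{c_*n/4}\big\}$$
has probability at least $1-e^{-cn}$. Let $\theta$ be an independent centered Gaussian vector with covariance $4\epsilon^{-2}P$. Then
\begin{equation}\label{eq:theta}
\E e^{\ii\langle\theta,v\rangle}=e^{-2\|Pv\|^2/\epsilon^2},\quad\E e^{-c\|\theta\|^2}\le(C\epsilon)^{\dim E},\quad\P(\|\theta\|>5\sqrt n/\epsilon)\le e^{-n}.
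\end{equation}
Since $q\le\sqrt n$, factors $C^q$ can always be absorbed into $e^{-cn}$.

\textbf{Step 1. The crowded case.}
We have $|\E_Xe^{\ii\langle\theta,X\rangle}|^2=\E_W\prod_a\cos(2\theta_aW_a)$. Lemma \ref{lem:decay} and \eqref{eq:theta} give
$$\P(\mathcal G_i)\le C^q\,\E e^{-2\|PX\|^2/\epsilon^2}\le C^q\,\E_\theta|\E_Xe^{\ii\langle\theta,X\rangle}|\le(C\epsilon)^q+e^{-cn}.$$
From now on $B$ is isolated, so that $\dim E=q-1$ and $\Lambda g=\Lambda g_0$.

\textbf{Step 2. A linear cutoff for the gradient.}
Let $\chi$ be the density of $\frac32+\sum_{j\ge1}\upsilon_j/(4j^2)$, where the $\upsilon_j$ are independent and uniform on $[-1,1]$. It is supported in $[1,2]$, and
$$|\hat\chi(s)|\le\prod_j\min(1,4j^2/|s|)\le Ce^{-c\sqrt{|s|}}.$$
Given $X$, the variable $\langle g,\Lambda X\rangle$ is centered Gaussian with variance $\|\Lambda X\|^2$. So $\E_g\chi(\langle g,\Lambda X\rangle)\ge c$ on $\mathcal G_i$. Define
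$$\varphi(t)=\E\big[\chi(\langle g,\Lambda X\rangle)\,e^{-\|PX\|^2/\epsilon^2}e^{\ii tX^T\Lambda X}\big],\qquad t_0=\frac1{\epsilon\sqrt q}.$$
By \eqref{eq:ess},
\begin{equation}\label{eq:G}
\P(\mathcal G_i)\le C^q\,t_0^{-1}\int_{-t_0}^{t_0}|\varphi(t)|\,dt.
\end{equation}

\textbf{Step 3. Squaring.}
Apply Jensen's inequality in $g$ and expand the square using $X=U+W$ and $X'=U-W$. With $b_0=\langle g,\Lambda U\rangle$ and $b=\langle\Lambda g,W\rangle$, we obtain
$$|\varphi(t)|^2\le\E\big[\chi(b_0+b)\chi(b_0-b)\,e^{-2\|PU\|^2/\epsilon^2}e^{-2\|PW\|^2/\epsilon^2}e^{4\ii t\langle\Lambda U,W\rangle}\big].$$
The product $\chi(b_0+b)\chi(b_0-b)$ vanishes unless $b_0\in[1,2]$. Its Fourier transform in $b$ is bounded by a constant times $|\hat\chi|*|\hat\chi|$. Hence
$$\chi(b_0+b)\chi(b_0-b)=\int\chi_{b_0}(s)e^{\ii sb}ds,\qquad|\chi_{b_0}(s)|\le C\mathbf 1_{[1,2]}(b_0)e^{-c\sqrt{|s|}}.$$
Insert this, write $e^{-2\|PW\|^2/\epsilon^2}=\E_\theta e^{\ii\langle\theta,W\rangle}$, and average over the signs of $W$. We get
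$$|\varphi(t)|^2\le C\,\E\Big[e^{-2\|PU\|^2/\epsilon^2}\mathbf 1_{[1,2]}(b_0)\int e^{-c\sqrt{|s|}}\prod_a|\cos(W_ax_a)|\,ds\Big],$$
where $x=\theta+\Lambda y$ and $y=4tU+sg$.

Each of the regions $\mathcal A^c$, $\{|s|>n^2\}$, $\{\|PU\|>\epsilon\sqrt n\}$ and $\{\|\theta\|>5\sqrt n/\epsilon\}$ contributes at most $e^{-cn}$. Outside them, for $|t|\le t_0$, we have $\|Py\|\le4\sqrt{n/q}+1$ and $\|y\|\le e^{c_*n/2}$, so Lemma \ref{lem:decay} applies. Since $\|x\|^2=\|\theta\|^2+\|\Lambda y\|^2$, averaging over $\theta$ gives
\begin{equation}\label{eq:phi}
|\varphi(t)|^2\le C^q\epsilon^{q-1}\Psi(t)+e^{-cn}\qquad(|t|\le t_0),
\end{equation}
where
$$\Psi(t)=\E\Big[e^{-2\|PU\|^2/\epsilon^2}\mathbf 1_{[1,2]}(b_0)\int e^{-c\sqrt{|s|}}e^{-c\|\Lambda(4tU+sg)\|^2}ds\Big].$$

\textbf{Step 4. Integration in $t$.}
Put $h=1+\|\Lambda\|_{\HS}$. We claim that
\begin{equation}\label{eq:Psi}
\int_\R\Big(1+\frac{t^2}{h^2}\Big)\Psi(t)\,dt\le C\,\E\frac{e^{-2\|PU\|^2/\epsilon^2}}{1+\|\Lambda U\|^2}\le\frac{C^q\epsilon^{q-1}}h+e^{-cn}.
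\end{equation}

For the first inequality, fix $U$ and let $u=\|\Lambda U\|$. We may assume $u>0$, as otherwise $b_0=0$. Using $\|\Lambda(4tU+sg)\|\ge\big|4|t|u-|s|\|\Lambda g\|\big|$, the integral over $t$ and $s$ is at most
$$\frac Cu\Big(1+\frac{1+\|\Lambda g\|^2}{u^2h^2}\Big).$$
We have $\P_g(b_0\in[1,2])\le\varrho(u):=u^{-1}e^{-1/(2u^2)}$ and $\E(1+\|\Lambda g\|^2)^2\le Ch^4$. By Cauchy--Schwarz, the expectation over $g$ is at most
$$C\big(u^{-1}\varrho(u)+u^{-3}\varrho(u)^{1/2}\big)\le C/(1+u^2).$$

For the second inequality, write $(1+u^2)^{-1}=\int_0^\infty e^{-v}e^{-vu^2}dv$. The expectation in the middle of \eqref{eq:Psi} then equals
$$\int_0^\infty e^{-v}\,\E_{\theta,g}\E_Ue^{\ii\langle x,U\rangle}dv,\qquad x=\theta+\sqrt{2v}\,\Lambda g.$$
Here $|\E_Ue^{\ii\langle x,U\rangle}|=|\E_Xe^{\ii\langle x,X\rangle/2}|^2=\E_W\prod_a\cos(W_ax_a)$. Discard $\mathcal A^c$, $\{v>n\}$ and $\{\|\theta\|>5\sqrt n/\epsilon\}$, and apply Lemma \ref{lem:decay} with $y=\sqrt{2v}\,g$. This gives the bound
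$$C^q\epsilon^{q-1}\int_0^\infty e^{-v}\det(I+cv\Lambda^2)^{-1/2}dv+e^{-cn}.$$
Since $\det(I+cv\Lambda^2)\ge1+cv\|\Lambda\|_{\HS}^2$, the integral is at most $C/h$. This proves \eqref{eq:Psi}.

By Cauchy--Schwarz and \eqref{eq:Psi}, $\int_\R\Psi^{1/2}dt\le(C^q\epsilon^{q-1}+\pi he^{-cn})^{1/2}$. With \eqref{eq:G} and \eqref{eq:phi} we conclude that
$$\P(\mathcal G_i)\le C^q\big(\epsilon^q+\epsilon\sqrt h\,e^{-cn}+e^{-cn}\big).$$
As $h\le C\sqrt n/\epsilon$, the proposition follows.
\end{proof}

\subsection{Completing the recursion}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Suppose that $\mathcal E_q(H)$ holds, together with the conclusion of Proposition \ref{prop:inc} for $Y=\{0\}$. Let $\mathcal U$ be spanned by $q$ orthonormal eigenvectors of the cluster. In type (R) take them of the form $(u,v)/\sqrt2$ from a singular value decomposition of $A$, so that $\mathcal U$ consists of balanced vectors.

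If $\lambda$ is an eigenvalue of the cluster, then $\|(H-\lambda)x\|\le\|x\|$ on $\mathcal U$. So every $x\in\mathcal U$ satisfies \eqref{eq:inc}. Put $\pi_i=\|P_{\mathcal U}e_i\|^2$. Summing the square of \eqref{eq:inc} over an orthonormal basis of $\mathcal U$ gives
$$\sum_{i\in V_1\setminus S}\pi_i\ge\kappa^2q\qquad(|S|\le\kappa n).$$
Thus more than $\kappa n$ indices $i\in V_1$ have $\pi_i\ge\kappa^2q/(2m)$. Since $\sum_i\pi_i=q$, at most $\kappa n/2$ indices have $\pi_i>2q/(\kappa n)$.

Let $B_i$ be the minor without the index $i$. By interlacing and Lemma \ref{lem:det}, the event $\mathcal E_{q-1}(B_i)\cap\mathcal G_i$ occurs for at least $\kappa n/2$ indices $i\in V_1$. Markov's inequality gives
$$\P(\mathcal E_q(H))\le\frac2{\kappa n}\sum_{i\in V_1}\P\big(\mathcal E_{q-1}(B_i)\cap\mathcal G_i\big)+e^{-cn}.$$
Each $B_i$ has the law of $B$, so Proposition \ref{prop:LO} finishes the proof. The argument for $\mathcal F_q$ is identical.
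\end{proof}

\section{Arithmetic structure}\label{sec:arith}

We now prove Proposition \ref{prop:inc} and Theorem \ref{thm:arith}. After excluding compressible vectors, we introduce a function $\Phi$ which dominates the small ball probability of $Hx$. We show that $\Phi$ is large only on a set of very small volume, and that such a set is unlikely to contain an approximate solution of $(H-\Delta)x\in Y$.

\subsection{Some preparations}
We use the Hanson--Wright inequality \cite{HW}. If $\zeta$ has independent centered coordinates with subgaussian norms at most $C$, then for every matrix $T$,
$$\P(|\zeta^TT\zeta-\E\zeta^TT\zeta|\ge t)\le2\exp\big(-c\min(t^2/\|T\|_{\HS}^2,\,t/\|T\|)\big).$$
We also use the standard fact that a matrix with at most $m$ rows and columns and bounded independent centered entries (or a symmetric matrix of this kind) has norm at most $C\sqrt n$ with probability at least $1-e^{-n}$.

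We write $\xi$ in law as $Z+\eta\omega$, where $\eta$ is a uniform sign independent of $(Z,\omega)$; such Bernoulli decompositions are studied in \cite{AGKW}. If $|\xi-\xi'|\le2K_0$, take $Z=(\xi+\xi')/2$ and $\omega=|\xi-\xi'|/2$. Otherwise take $Z=\xi$ and $\omega=0$. Then
$$0\le\omega\le K_0,\qquad\P(\omega\ge K_0^{-1})\ge p_0,\qquad\E Z^2\le\E\xi^2.$$

\begin{fact}\label{fact:det}
Let $M$ be an $m\times m$ symmetric matrix whose entries on and above the diagonal are independent, with second moments at most $C$. With probability at least $1-e^{-n}$ we have $\det(I+M^2/n)\le e^{C_1n}$. On this event, for each $\vartheta>0$, fewer than $\vartheta n$ eigenvalues of $M$ exceed $e^{C_1/\vartheta}\sqrt n$ in modulus.
\end{fact}

\begin{proof}
Put $a_i=\sum_{j\le i}M_{ij}^2/n$ and $b_i=\sum_{j>i}M_{ij}^2/n$. By Hadamard's inequality the determinant is at most $\prod_i(1+a_i)\prod_i(1+b_i)$. Each of the two products has independent factors, so Cauchy--Schwarz gives $\E\det(I+M^2/n)^{1/2}\le C^m$. Now apply Markov's inequality. The last assertion is immediate.
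\end{proof}

Finally, splitting $\R$ into periods of $\sin^2(tu)$ gives, for $D,s>0$ and $t\neq0$,
\begin{equation}\label{eq:period}
\int_\R e^{-u^2/D^2-s\sin^2(tu)}du\le C(D+|t|^{-1})s^{-1/2}.
\end{equation}

\subsection{Excluding compressible vectors}

\begin{lemma}\label{lem:T}
There is a constant $c_0\in(0,1)$ with the following property. Let $G=(\eta_{ij}\omega_{ij})$ have at most $m$ rows and columns, with independent uniform signs $\eta_{ij}$ and fixed $\omega_{ij}\in[0,K_0]$. Suppose that each column has at least $p_0n/8$ entries with $\omega_{ij}\ge K_0^{-1}$. Let $E,F$ be fixed subspaces of dimension at most $c_0n$. Then with probability at least $1-e^{-c_0n}$,
$$\dist(Gu,F)\ge c_0\sqrt n\|u\|\quad\text{for all }u\in E.$$
\end{lemma}

\begin{proof}
For a unit vector $u$, the coordinates of $Gu$ are independent, centered and uniformly subgaussian. Their variances are at most $K_0^2$ and sum to at least $bn$, where $b=p_0/(8K_0^2)$. So $\E\dist(Gu,F)^2\ge bn-K_0^2\dim F\ge bn/2$ if $c_0$ is small. By Hanson--Wright, $\dist(Gu,F)^2\ge bn/4$ with probability at least $1-e^{-cn}$. On the event $\|G\|\le C\sqrt n$ it suffices to have this on a net of the unit sphere of $E$ with $C^{\dim E}$ points. For small $c_0$ a union bound concludes the proof.
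\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:inc}]
Write $H=M+G$, where $G$ collects the terms $\eta_{ij}\omega_{ij}$ of the off-diagonal copies of $\xi$. Condition on $M$ and $(\omega_{ij})$. Outside an event of probability $e^{-cn}$, each column has at least $p_0n/4$ entries with $\omega_{ij}\ge K_0^{-1}$, and $M$ satisfies the conclusion of Fact \ref{fact:det}.

Let $\vartheta>0$ be a small constant. Truncating singular values gives $M=M_0+M_1$ with $\operatorname{rank}M_1\le\vartheta n$ and $\|M_0\|\le e^{C_1/\vartheta}\sqrt n$. In type (R), both matrices have the block form of $H$. Put $H_0=M_0+G$. We may assume $\|H_0\|\le K_1\sqrt n$, where $K_1\ge1$ depends on $\vartheta$. Let $F$ be the sum of $Y$ and the range of $M_1$, and let $F_R$ be its projection onto $\R^R$.

For a side $V$, a subspace $E\subset\R^V$ and a set $R\subset V^*$, call $(E,R)$ \emph{expanding} if $\dist((H_0u)_R,F_R)\ge c_0\sqrt n\|u\|$ for all $u\in E$. In that case, with $\rho=c_0/(4K_1)$,
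\begin{equation}\label{eq:exp}
\dist((H_0u)_R,F_R)\ge\tfrac12c_0\sqrt n\quad\text{for all unit }u\in\R^V\text{ with }\dist(u,E)\le\rho.
\end{equation}
We claim that with probability at least $1-e^{-cn}$ the following pairs are expanding, for all sides $V$ and all $S\subset V$ with $|S|\le\vartheta n$:
\begin{itemize}
\item in type (S), the pair $(\R^S,V\setminus S)$;
\item in type (R), the pairs $(\R^S,V^*)$ and $(E_S,V\setminus S)$, where $E_S=F_{V^*}+H_0\R^S\subset\R^{V^*}$.
\end{itemize}
Indeed, apply Lemma \ref{lem:T} to the corresponding rectangular block of $G$, with the subspace $F_R+(M_0E)_R$. For the last pair, note that $E_S$ depends only on the signs joining $S$ to $V^*$, which are independent of the block joining $V\setminus S$ to $V^*$. All dimensions are at most $3\vartheta n+4$. For small $\vartheta$ there are at most $e^{c_0n/2}$ sets $S$, so the claim follows. We now fix $\vartheta$.

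Let $x,\Delta$ be as in the proposition, with $\kappa\le\vartheta$. Normalize so that $x$ has norm one on each side. Then
\begin{equation}\label{eq:res}
\dist((H_0x-\Delta x)_R,F_R)\le2\kappa\sqrt n\quad\text{for all }R\subset[m].
\end{equation}
If \eqref{eq:inc} fails, then $\|x_{V\setminus S}\|\le2\kappa$ for some $V$ and $S$ as above.

In type (S), $\|\Delta\|\le K\sqrt n$ by definition. If $\|x_{V\setminus S}\|\le2\kappa\le\rho$, then \eqref{eq:exp} and \eqref{eq:res} with $R=V\setminus S$ give $c_0/2\le2\kappa(1+K)$. This is false for small $\kappa$.

In type (R), suppose first that $|\nu_{V^*}|>L_0\sqrt n$ for a side $V$, so that $|\nu_V|\le K^2\sqrt n/L_0$. By \eqref{eq:res}, $x_{V^*}$ is within $(K_1+2)/L_0$ of $F_{V^*}=E_\emptyset$. For large $L_0$, \eqref{eq:exp} for $(E_\emptyset,V)$ and \eqref{eq:res} give $c_0/2\le2\kappa+K^2/L_0$. This is false if $\kappa\le c_0/8$ and $L_0$ is large. So $\|\Delta\|\le L_0\sqrt n$, and we fix $L_0$.

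Next suppose that $\|x_{V\setminus S}\|\le2\kappa\le\rho$. Then \eqref{eq:exp} for $(\R^S,V^*)$ and \eqref{eq:res} force $|\nu_{V^*}|\ge c_0\sqrt n/4$. By \eqref{eq:res} again,
$$\dist(x_{V^*},E_S)\le8\kappa(1+K_1)/c_0,$$
which is at most $\rho$ for small $\kappa$. Now \eqref{eq:exp} for $(E_S,V\setminus S)$ and \eqref{eq:res} give $c_0/2\le2\kappa(1+L_0)$, which is false for small $\kappa$.
\end{proof}

\subsection{Fourier replacement}
Put $\psi(t)=\E\sin^2(t\omega)$. Then
$$|\E e^{\ii t\xi}|\le e^{-\psi(t)/2},\qquad\psi(t+t')\le2\psi(t)+2K_0^2t'^2.$$
Let $\mathcal P$ be the set of pairs $\{a,b\}$ with $a\in V_1$, $b\in V_2$ and $a\ne b$. With $\theta$ uniform on $[-n^{-1/2},n^{-1/2}]^m$, define
$$\Phi_\beta(x)=\E_\theta\exp\Big(-\beta\sum_{\{a,b\}\in\mathcal P}\psi(\theta_ax_b+\theta_bx_a)\Big)\le1.$$
Let $\zeta$ equal $2\eta\omega$ with probability $1/32$, and $0$ otherwise. It is bounded and symmetric, and
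\begin{equation}\label{eq:zeta}
e^{-\psi(t)/8}\le\E e^{\ii t\zeta}=1-\psi(t)/16\le e^{-\psi(t)/16}.
\end{equation}

\begin{lemma}\label{lem:F}
\begin{enumerate}
\item For $R\ge1$ and all $x,y$, we have $\P(\|Hx-y\|\le Rn)\le(CR)^m\Phi_{1/2}(x)$.
\item If $\|x-x'\|\le\sqrt n$ and $0<\beta\le1$, then $\Phi_{2\beta}(x')\le C^m\Phi_\beta(x)$.
\item Let $\tilde H$ be symmetric, with independent copies of $\zeta$ on a subset of $\mathcal P$ and zeros elsewhere. Then $\Phi_{1/8}(x)\le C^m\E\exp(-\|\tilde Hx\|^2/n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), cover the ball of radius $Rn$ by $(CR)^m$ cubes of side $\sqrt n$ and apply \eqref{eq:ess}. For (2), use the second inequality for $\psi$ together with $\sum_{\mathcal P}(\theta_az_b+\theta_bz_a)^2\le2\|\theta\|^2\|z\|^2\le2m$, where $z=x-x'$. For (3), by \eqref{eq:zeta} the integrand is at most $\E e^{\ii\langle\theta,\tilde Hx\rangle}$, which is nonnegative for every $\theta\in\R^m$. The density of $\theta$ is at most $C^m$ times that of $N(0,2I/n)$, and integrating against the latter gives the claim.
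\end{proof}

\subsection{The volume of the concentrated vectors}
Call $x\neq0$ \emph{incompressible} if it satisfies \eqref{eq:inc}, and put $D(x)=\|x\|/\sqrt n$. As in \cite{RV}, such vectors are spread. After the $\lfloor\kappa n\rfloor$ largest coordinates on a side are removed, the others are at most $\|x\|/\sqrt{\kappa n}$ in modulus, and at least $\kappa^3n/2$ of them are at least $\kappa\|x\|/\sqrt{2m}$.

A perturbation of norm $\sqrt n$ moves at most $n/t^2$ coordinates by more than $t$. Consequently there are constants $\kappa_1\in(0,1)$ and $D_0\ge1$ with the following property. If $D\ge D_0$, then every vector within $\sqrt n$ of an incompressible $x$ with $D\le D(x)<2D$ belongs to
$$\mathcal S(D)=\big\{x:\|x\|\le4D\sqrt n,\ \text{each side has at least $\kappa_1n$ indices with }\kappa_1D\le|x_a|\le D/\kappa_1\big\}.$$

\begin{lemma}\label{lem:vol}
There is a constant $C_2$ such that for every $L\ge1$ there is $c_L\in(0,1)$ for which, when $n$ is large in terms of $L$ and $1\le D\le e^{c_Ln}$,
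$$\vol\{x\in\mathcal S(D):\Phi_{1/8}(x)\ge(L/D)^m\}\le(C_2D/L^2)^m.$$
\end{lemma}

\begin{proof}
In this proof $C$ and $c$ do not depend on $L$. Put $d=\lfloor\gamma n\rfloor$, where the constant $\gamma\le\kappa_1/12$ is chosen in Step 2. For $x\in\mathcal S(D)$, choose on each side $V$ three disjoint \emph{blocks} of $d$ indices on which $\kappa_1D\le|x_a|\le D/\kappa_1$. There are at most $4^m$ choices, so we may fix the blocks and consider only the corresponding $x$. Let $I_V$ be the union of the blocks in $V$.

\textbf{Step 1. Regular blocks.}
Put $t_1=\kappa_1/(K_0D)$. Given $\alpha\in(0,1)$, say that $x$ is \emph{regular} on a block $I$ if $\sum_{a\in I}\psi(tx_a)\ge\alpha n$ for all $t\in[t_1,1]$.

For $t\ge t_1$, Jensen's inequality conditional on $\omega\ge K_0^{-1}$ and \eqref{eq:period} give
$$\int_\R e^{-u^2/D^2-\psi(tu)/\alpha}du\le CD\sqrt\alpha.$$
Hence the set where $\|x\|\le4D\sqrt n$ and $\sum_{a\in I}\psi(tx_a)\le2\alpha n$ has volume at most $e^{18n}(CD)^m\alpha^{d/2}$. The sum is $CnD$-Lipschitz in $t$, so it suffices to consider $CD/\alpha$ values of $t$. As $D\le e^n$, we can fix $\alpha=\alpha(L)$ so that the vectors which fail to be regular on some block have volume at most $(D/L^2)^m$.

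Suppose that $x$ is regular on $I$, and let $\zeta_a$ be independent copies of $\zeta$. For $|t|\le t_1$ we have $\sum_{a\in I}\psi(tx_a)\ge cnD^2t^2$. With $t\sim N(0,2/n)$, \eqref{eq:zeta} gives
\begin{equation}\label{eq:row}
\sup_{s\in\R}\E e^{-(\sum_{a\in I}\zeta_ax_a-s)^2/n}\le\E_te^{-\sum_{a\in I}\psi(tx_a)/16}\le\frac CD+e^{-\alpha n/16}+2e^{-n/4}\le\frac{C+3}D,
\end{equation}
provided that $c_L\le\alpha/16$.

\textbf{Step 2. Small singular values.}
Let $n/4\le r\le m$. Let $M,M'$ be independent $r\times3d$ matrices with i.i.d.\ entries $\zeta$, with columns indexed by $I_V$, and put $Q=[M,M']$. Group the columns of $Q$ according to the three blocks, into $r\times2d$ matrices $Q_1,Q_2,Q_3$.

Put $v_0=\E\zeta^2$, and let $\Theta$ be the number of eigenvalues of $Q^TQ$ below $v_0r/2$. Let $\Theta_{ij}$ be the number of singular values of $\Xi_{ij}=Q_i^TQ_j-\E Q_i^TQ_j$ above $v_0r/18$. The matrix $Q^TQ-v_0rI$ consists of the nine blocks $\Xi_{ij}$. It is therefore within $v_0r/2$ in norm of a matrix of rank at most $\sum_{i,j}\Theta_{ij}$. Hence $\Theta\le\sum_{i,j}\Theta_{ij}$, and
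\begin{equation}\label{eq:three}
D^\Theta\le\sum_{i,j}D^{9\Theta_{ij}}.
\end{equation}

Suppose that $\Theta_{ij}\ge l\ge1$. Then $\operatorname{tr}(O^T\Xi_{ij}O')\ge lv_0r/18$ for some $2d\times l$ matrices $O,O'$ of norm at most one. The operator norm unit ball of these matrices has a $\frac14$-net with at most $9^{2dl}$ points. By bilinearity, some pair from the net gives at least $lv_0r/36$.

For a fixed pair, the trace is a centered quadratic form in the entries of $Q$. Its matrix has norm at most $1$ and squared Hilbert--Schmidt norm at most $rl$. By Hanson--Wright,
$$\P(\Theta_{ij}\ge l)\le2\cdot9^{4dl}e^{-crl}.$$
We fix $\gamma$ so small that this is at most $e^{-c'nl}$ for a constant $c'>0$. If $c_L\le c'/18$, then
\begin{equation}\label{eq:mom}
\E D^{9\Theta_{ij}}\le2.
\end{equation}

\textbf{Step 3. The second moment.}
For $\mathbf u\in\R^{I_V}$ and $\mathbf v\in\R^r$ put
$$\phi(\mathbf u,\mathbf v)=\E\exp\big(-(\|M\mathbf u\|^2+\|M^T\mathbf v\|^2)/n\big).$$
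Inserting the Gaussian factor $e^{16n-\|\mathbf v\|^2/D^2}$ gives
$$\int_{\|\mathbf v\|\le4D\sqrt n}e^{-\|Q^T\mathbf v\|^2/n}d\mathbf v\le C^mD^r\det(I+D^2Q^TQ/n)^{-1/2}\le C^mD^{r-6d+\Theta}.$$
By \eqref{eq:three}, it follows that
$$\int_{\|\mathbf v\|\le4D\sqrt n}\phi(\mathbf u,\mathbf v)^2d\mathbf v\le C^mD^{r-6d}\sum_{i,j}\E\big[D^{9\Theta_{ij}}e^{-(\|M\mathbf u\|^2+\|M'\mathbf u\|^2)/n}\big].$$
Let $\mathbf u$ be regular on all three blocks. Each $\Theta_{ij}$ depends on at most two of $Q_1,Q_2,Q_3$. Condition on those two, and apply \eqref{eq:row} on the remaining block to each of the $2r$ rows of $M$ and $M'$. By \eqref{eq:mom}, each expectation is at most $2(C/D)^{2r}$. The vectors $\mathbf u$ range over a set of volume at most $(CD)^{3d}$. So the integral of $\phi^2$ over regular $\mathbf u$ and $\|\mathbf v\|\le4D\sqrt n$ is at most $C^mD^{-r-3d}$.

Now apply Lemma \ref{lem:F}(3), keeping only the pairs that join $I_V$ to $V^*\setminus I_{V^*}$ for some side $V$. This gives
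$$\Phi_{1/8}(x)\le C^m\prod_V\phi\big(x_{I_V},x_{V^*\setminus I_{V^*}}\big),$$
where $r=|V^*|-3d$ in the factor for $V$. There is one factor in type (S) and there are two in type (R). The arguments of the factors partition the coordinates of $x$. Hence the integral of $\Phi_{1/8}^2$ over the $x$ that are regular on all blocks is at most $C^mD^{-m}$. By Markov's inequality, those with $\Phi_{1/8}(x)\ge(L/D)^m$ have volume at most $(CD/L^2)^m$. Together with Step 1, this proves the lemma.
\end{proof}

\subsection{From volume to probability, and proof completion}
Let $\Omega$ be the event $\det(I+H^2/n)\le e^{C_1n}$. Call $x$ a \emph{solution} if $\dist((H-\Delta)x,Y)\le n$ for some shift $\Delta$ with $\|\Delta\|\le L_0\sqrt n$. If $x$ is a solution, then so is $x/2$.

\begin{lemma}\label{lem:first}
Let $\mathcal T$ be a fixed set of vectors of norm at most $e^{2n}$, and let $\mathcal T^+$ be its open $\sqrt n$-neighborhood. Then
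$$\P(\Omega\cap\{\mathcal T\text{ contains a solution}\})\le C^m\vol(\mathcal T^+)\sup_{x\in\mathcal T}\Phi_{1/4}(x/2).$$
\end{lemma}

\begin{proof}
On $\Omega$ we have $\|H\|\le e^{Cn}$. A pair $(\Delta,y)$ with $y\in Y$ has at most four real parameters. So there is a fixed list of $C^m$ pairs, each with $\|\Delta\|\le L_0\sqrt n$, such that on $\Omega$ every solution $x\in\mathcal T$ satisfies $\|(H-\Delta)x-y\|\le2n$ for one of them.

On $\Omega$, the ellipsoid $\{z:\|z\|^2+\|Hz\|^2/n<n\}$ has volume at least $C^{-m}$. For each $z$ in it, $x'=x+z$ lies in $\mathcal T^+$ and satisfies $\|(H-\Delta)x'-y\|\le(3+L_0)n$. By Markov's inequality and Fubini's theorem, each pair contributes a probability of at most
$$C^m\int_{\mathcal T^+}\P\big(\|(H-\Delta)x'-y\|\le(3+L_0)n\big)\,dx'.$$
By Lemma \ref{lem:F}(1) the integrand is at most $C^m\Phi_{1/2}(x'/2)$. By Lemma \ref{lem:F}(2) this is at most $C^m\sup_{x\in\mathcal T}\Phi_{1/4}(x/2)$.
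\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arith}]
We work on the intersection of $\Omega$ with the event of Proposition \ref{prop:inc}.

\textbf{Step 1. Solutions are not concentrated.}
We show that there are constants $L$ and $c_3\in(0,1)$ such that, outside an event of probability $e^{-cn}$, every incompressible solution with $D(x)\le e^{c_3n}$ satisfies
\begin{equation}\label{eq:thr}
\Phi_{1/4}(x)\le(L/D(x))^m.
\end{equation}
The inequality is trivial when $D(x)\le L$. By repeated halving, any counterexample therefore yields a counterexample $x$ for which $x/2$ satisfies \eqref{eq:thr}.

For $D\ge L/2$ a power of two, let $\mathcal T_D$ be the deterministic set of incompressible $x$ with $D\le D(x)<2D$ such that \eqref{eq:thr} fails for $x$ and holds for $x/2$. Take $L\ge2D_0$. Then $\mathcal T_D^+\subset\mathcal S(D)$, and Lemma \ref{lem:F}(2) gives $\Phi_{1/8}\ge(L/(C_3D))^m$ on $\mathcal T_D^+$, for a constant $C_3$. Take also $L\ge C_3$ and put $c_3=c_{L/C_3}$. For $D\le e^{c_3n}$, Lemmas \ref{lem:vol} and \ref{lem:first} bound the probability that $\mathcal T_D$ contains a solution by
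$$C^m(CD/L^2)^m(2L/D)^m\le(C'/L)^m,$$
where $C'$ does not depend on $L$. Fix $L\ge eC'$ and sum over the $O(n)$ values of $D$.

\textbf{Step 2. Solutions are far from the lattice.}
Let $\alpha'\in(0,1/2)$ be a small constant. Let $x\ne0$ and $\Delta$ satisfy the hypotheses of the theorem. By Proposition \ref{prop:inc}, $x$ is incompressible and $\|\Delta\|\le L_0\sqrt n$. Suppose that
$$\sum_a\sin^2(w_ax_a)<\alpha'^2\min(n,\|x\|^2).$$
Put $j=\lceil\sqrt n/\|x\|\rceil$, so that $j\min(\sqrt n,\|x\|)\le2\sqrt n$, and let $\tilde x=jx/\alpha'$. Then $\tilde x$ is a solution, because $2n^{3/4}/\alpha'\le n$. If $c_*<c_3$, then $1/\alpha'\le D(\tilde x)\le e^{c_3n}$. Using $|\sin jt|\le j|\sin t|$ and Step 1,
\begin{equation}\label{eq:last}
\sum_a\sin^2(\alpha'w_a\tilde x_a)\le4\alpha'^2n,\qquad\Phi_{1/4}(\tilde x/2)\le(2L/D(\tilde x))^m.
\end{equation}

For a power of two $D\in[1/(2\alpha'),e^{c_3n}]$, let $\mathcal T'_D$ be the set of $\tilde x$ that satisfy \eqref{eq:last} and $D\le D(\tilde x)<2D$. Let $J_w=\{a:K_0^{-1}\le|w_a|\le K_0\}$. Every $x'$ within $\sqrt n$ of $\mathcal T'_D$ satisfies
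$$\|x'\|^2/D^2+\alpha'^{-2}\sum_{a\in J_w}\sin^2(\alpha'w_ax'_a)\le Cn.$$
By \eqref{eq:period} with $s=\alpha'^{-2}$ and $t=\alpha'w_a$, these $x'$ have volume at most $(CD)^m(\alpha')^{p_0n/4}$. Lemma \ref{lem:first} bounds the probability that $\mathcal T'_D$ contains a solution by $(CL)^m(\alpha')^{p_0n/4}$. This is at most $e^{-m}$ for small $\alpha'$. Summing over $D$ and choosing $c_*\le\alpha'^2$ small enough completes the proof.
\end{proof}

\section{Proof of the sharpness results}\label{sec:aux}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
(1) The ordered singular values of a real Gaussian matrix have density proportional to
$$\prod_{i<j}(\sigma_i-\sigma_j)(\sigma_i+\sigma_j)\prod_i\sigma_i^{N-n}e^{-\sigma_i^2/2}.$$
Contract $\sigma_k,\dots,\sigma_{k+\ell}$ towards their mean by a factor $t\in(0,1]$. This map preserves the ordering and has Jacobian $t^\ell$. It multiplies the product of the differences within the cluster by $t^{\ell(\ell+1)/2}$. The rest of the density is a symmetric log-concave function of the cluster variables, as long as they lie between the neighboring singular values. It therefore does not decrease under the contraction. Hence, for every $b>0$,
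$$\P(\sigma_k-\sigma_{k+\ell}\le tb)\ge t^{\ell(\ell+3)/2}\,\P(\sigma_k-\sigma_{k+\ell}\le b).$$
We have $\sum_k(\sigma_k-\sigma_{k+\ell})\le\ell\sigma_1$ and $\E\sigma_1\le C\sqrt n$. By Markov's inequality, for $b=C'\ell/\sqrt n$ with $C'\ge1$ large, the probability on the right is at least $1/2$ for at least half of the indices $k$. Take $t=\epsilon/C'$.

(2) Let $\xi$ take each of the values $\pm2^j$, $j\ge1$, with probability $2^{-j(s+1/2)}$, and the value $0$ with the remaining positive probability. Let $M\geq2$ be a power of two. With probability at least $c_\ell M^{-(s+1/2)(\ell+1)}$, the upper left $(\ell+1)\times(\ell+1)$ block of $A$ is $MI$ and the other entries have Hilbert--Schmidt norm at most $Cn$. On this event $\sigma_{\ell+1}\ge M$, while
$$\sigma_1\le\left\|\begin{pmatrix}M&Cn\\Cn&Cn\end{pmatrix}\right\|\le M+\frac{3C^2n^2}{2M}.$$
So $\sigma_1-\sigma_{\ell+1}\le\epsilon\ell n^{-1/2}$ with $\epsilon=O(n^{5/2}/M)$. For $\ell\ge2s$ we have $\ell(\ell+3)/2>(s+1/2)(\ell+1)$. Taking $M$ of the order of a large fixed power of $n$ and letting $n\to\infty$ contradicts the proposed bound, for any $C$ and $c$.
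\end{proof}

\end{document}
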